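\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\Zo}{\mathcal Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\capacity}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Chebyshev polynomials on an arbitrary continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

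\begin{abstract}
We find the asymptotics of the Chebyshev polynomials of an arbitrary plane continuum, and of their norms, along a set of degrees of logarithmic density one. The answer is the Christiansen--Simon--Zinchenko formula with one more local factor, which is trivial on smooth arcs. For the Koch snowflake, the Koch arc and whole-plane SLE arcs, the full sequence of Widom factors converges (in probability for SLE). The limit exceeds one and is given by an extremal problem for entire functions.
\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\C$ be a continuum with more than one point. Its $n$th \emph{Chebyshev polynomial} $T_n$ is the monic polynomial of degree $n$ whose supremum norm on $K$ is least, and its \emph{Widom factors} are
\[
\W_n=\W_n(K)=\frac{\|T_n\|_K}{\capacity(K)^n}\ge1 .
\]
We write $\phi$ for the conformal map of the unbounded component $\Omega$ of $\widehat\C\setminus K$ onto $\{|w|>1\}$ with $\phi(z)\sim z/\capacity(K)$. The Green function $g=\log|\phi|$ is extended by zero off $\Omega$.

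The asymptotic theory of $T_n$ has been developed for smooth sets. Faber \cite{Fab} showed that $\W_n\to1$ for analytic Jordan curves, Widom \cite{Wid} treated systems of smooth curves, and finitely many corners and cusps are allowed in \cite{MDRW}. Arcs resisted much longer. Confirming a conjecture of Christiansen, Simon and Zinchenko \cite{CSZ}, Buchecker, Eichinger, Rubin and Wennman \cite{BERW} recently proved that on an analytic arc
\begin{equation}\label{eq:CSZ}
\W_n\to\frac1{\rho(\infty)},\qquad
\frac{T_n}{\capacity(K)^n\phi^n}\to\frac{\rho}{\rho(\infty)} .
\end{equation}
Here $\rho$ is the outer function whose modulus on each side of the arc is the share of harmonic measure belonging to that side, $|\phi'_\pm|/(|\phi'_+|+|\phi'_-|)$.

For rough sets the literature offers bounds. Andrievskii \cite{And} proved that $\W_n=O(\log n)$ for every continuum, and that $\W_n=O(1)$ for quasiconformal curves and arcs, such as the Koch snowflake. The purpose of this paper is to obtain asymptotics with no regularity assumption at all.

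Let $\HH$ be the upper half-plane and $\Psi(\xi)=\phi^{-1}(e^{-i\xi})$, so that $g(\Psi(\xi))=\Im\xi$ on $\HH$. To an angle $\theta$ and a height $\delta>0$ we attach the point and the length
\[
z=\Psi(\theta+i\delta),\qquad r=\delta\,|\Psi'(\theta+i\delta)| .
\]
Given a degree $n$ and a large parameter $H$, take $\delta=H/n$ and set
\begin{align*}
\rho_{n,H}(\theta)&=\int_{|t-\theta|\le H\delta}e^{-|\Psi(t)-z|^2/r^2}dt\ \Big/\int_{|t-\theta|\le\pi}e^{-|\Psi(t)-z|^2/r^2}dt,\\
A_{n,H}(\theta)&=e^{-H}\max\big\{|p(z)|:\ p\text{ holomorphic and }|p|\le e^{ng}\text{ in }B(z,H^3r)\big\}.
\end{align*}
Both numbers lie in $(0,1]$ and describe $K$ near $z$. The first is the share of the harmonic measure near $z$ which comes from the same side as $z$. The second measures how nearly the Bernstein--Walsh inequality can be attained locally. On an analytic arc, if $n\to\infty$ and then $H\to\infty$, they tend to $|\rho_\pm|$ and to $1$, respectively.

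\begin{thm}\label{thm:A}
Let $K$ be any continuum. There are a sequence $H_n\to\infty$, which may be taken to grow as slowly as we please, and a set $\mathcal N\subset\mathbb N$ of logarithmic density one, such that the following holds. Let $D_n$ be the outer function on $\Omega$ with $D_n(\infty)>0$ and $|D_n\circ\Psi|=\rho_{n,H_n}A_{n,H_n}$ on $\R$. Then, as $n\to\infty$ in $\mathcal N$,
\[
\W_n=\frac{1+o(1)}{D_n(\infty)},\qquad
T_n=\capacity(K)^n\,\phi^n\,\frac{D_n}{D_n(\infty)}\,\big(1+o(1)\big),
\]
the latter locally uniformly on $\Omega$.
\end{thm}

The dependence of $D_n$ on $n$ reflects the fact that $K$ may look different at different scales. When its small-scale statistics settle down, we get a limit. Put
\[
h_{\theta,\delta}(\xi)=i+\frac{\Psi(\theta+\delta\xi)-\Psi(\theta+i\delta)}{\delta\,\Psi'(\theta+i\delta)},\qquad\xi\in\HH,
\]
and let $\sP_\delta$ be the law of $h_{\theta,\delta}$ for uniformly distributed $\theta$, in the topology of locally uniform convergence. For a univalent $h$ on $\HH$, let $v_h=\Im h^{-1}$ on $h(\HH)$ and $v_h=0$ elsewhere, and define
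\[
a_H(h)=e^{-H}\max\big\{|p(h(iH))|:\ p\text{ entire},\ |p|\le e^{v_h}\text{ on }\C\big\}.
\]

\begin{thm}\label{thm:B}
Suppose that $\sP_\delta$ converges weakly as $\delta\to0$ to a law $\sP$ with no atom at the identity map. Then the Widom factors converge, and
\begin{equation}\label{eq:WP}
\lim_{n\to\infty}\W_n=\W(\sP):=\lim_{H\to\infty}\exp\Big(-\int\log a_H\,d\sP\Big).
\end{equation}
Moreover, $1<\W(\sP)<\infty$.
\end{thm}

We apply this circle of ideas to the standard deterministic and random fractal curves.

\begin{thm}\label{thm:C}
{\rm(a)} The Widom factors of the Koch snowflake and of the Koch arc converge to one and the same constant in $(1,\infty)$. For both sets, $T_n/(\capacity(K)\phi)^n\to1$ locally uniformly on $\Omega$.

{\rm(b)} Let $0<\kappa\le4$, and let $K$ be the whole-plane $\mathrm{SLE}_\kappa$ arc stopped at capacity one. There is a deterministic $w_\kappa\in(1,\infty)$ such that, in probability, $\W_n\to w_\kappa$ and $T_n/\phi^n\to1$ locally uniformly on $\Omega$.
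\end{thm}

Thus the difference between curves and arcs expressed by \eqref{eq:CSZ} disappears in part (a). The excess of the limit over one comes entirely from the new factor $A_{n,H}$.

\subsection{Outline of the proofs}
We magnify $K$ around a point which is typical for harmonic measure. A counting argument shows that the magnified Green functions form a tight family (Section~\ref{s:blow}). At most scales their limits are of two kinds only (Section~\ref{s:profiles}). One sees either a straight line, with harmonic measure on one or both sides, or a single domain whose boundary twists almost everywhere. Averaging over scales in this way is the scenery flow method of Furstenberg and Hochman; see \cite{Hoc}.

In \cite{BERW} the upper bound comes from Faber polynomials and the lower bound from an explicit discrete measure. Neither construction is available to us. For the upper bound we take the extremal measure of the dual problem and multiply its Cauchy transform by the local extremal function for $A_{n,H}$. A jump formula for twisting boundaries then shows that the measure must have a definite mass near $z$, and these masses can be added up. This is where we use the mutual singularity of harmonic measures found by Bishop, Carleson, Garnett and Jones \cite{BCGJ}. The lower bound is immediate at twisting points, since $T_n/\|T_n\|_K$ competes in the local problem. At flat points it follows from the inequality $|F_+|+|F_-|\le1$ between the amplitudes on the two sides, which is the constraint in the limiting extremal problem of \cite{BERW}.

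\subsection{Discussion}
One cannot expect a limit for every continuum. For the connected Julia set of a polynomial of degree $d$ we have $\W_{dn}=\W_n$ \cite{KB}, so the Widom factors converge only if they are constant. Our proof of Theorem~\ref{thm:A} gives no information about the exceptional degrees, and the arguments yield no rates. We do not know the numerical values of the constants in Theorem~\ref{thm:C}, nor whether part (b) holds almost surely.

\section{Blow-ups of the Green function}\label{s:blow}

\subsection{Notation and classical estimates}
We may assume that $K=\widehat\C\setminus\Omega$, that $0\in K$ and that $\capacity(K)=1$. The symbols $\E$ and $\PP$ refer to a uniformly distributed angle $\theta$. We take $0<\delta\le1$, and implied constants are absolute until Section~\ref{s:ex}. The measure $\Delta g$ is the image of $d\theta$ on $[0,2\pi)$ under the boundary values of $\Psi$.

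With $\ell(\zeta)=z+\delta\Psi'(\theta+i\delta)(\zeta-i)$, the \emph{blow-up} at $(\theta,\delta)$ is the pair
\begin{equation}\label{eq:blow}
h(\xi)=\ell^{-1}\big(\Psi(\theta+\delta\xi)\big)=h_{\theta,\delta}(\xi),\qquad v=\delta^{-1}g\circ\ell .
\end{equation}
Its law is denoted by $\sQ_\delta$. We have $h(i)=i$, $h'(i)=1$ and $v(h(\xi))=\Im\xi$, and $\Delta v$ is the image under $h$ of Lebesgue measure on an interval of length $2\pi/\delta$. The blow-up of a measure $\nu$ on $K$ is $\delta^{-1}(\ell^{-1})_*\nu$.

By Koebe's theorems, $r\asymp\dist(z,K)$, the maps $h_{\theta,\delta}$ lie in a compact family independent of $K$, and their limits as $\delta\to0$ are univalent. For $w\in\C$, $s>0$ and $R\ge1$ we also have
\begin{equation}\label{eq:pack}
\PP\big(s\le r\le2s,\ |z-w|\le Rs\big)\lesssim R^2\delta .
\end{equation}
Indeed, $\Psi$ maps the union of the segments $[\theta+i\delta,\theta+2i\delta]$ over these $\theta$ injectively into $B(w,CRs)$, with $|\Psi'|\asymp s/\delta$, and we compare areas. Finally, let $g^*(w,s)$ be the maximum of $g$ on $\overline B(w,s)$. Beurling's projection theorem gives
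\begin{equation}\label{eq:beur}
g^*(w,s)\lesssim(s/t)^{1/2}g^*(w,t),\qquad\dist(w,K)\le s\le t\lesssim1 .
\end{equation}

\subsection{Tightness}
Write $\langle\zeta\rangle=1+|\zeta-i|$. For a positive measure $\nu$ on $K$ of mass $2\pi$, put
\[
m=\sup_{\zeta\in\C}\frac{v(\zeta)}{\langle\zeta\rangle^3}\ge1,\qquad
N=\frac1\delta\int\Big(\frac r{|w-z|}\Big)^3d\nu(w).
\]

\begin{lem}\label{lem:tight}
For $s\ge1$ we have $\PP(m>s)\lesssim s^{-1}$ and $\PP(N>s)\lesssim s^{-1/2}$.
\end{lem}

\begin{proof}
Let the supremum defining $m$ be attained at $\ell^{-1}(w)$, and put $t=r+|w-z|$ and $R=t/r$. Since $g$ grows logarithmically, $t\lesssim1$. We have $g(w)=m\delta R^3$, and maximality gives $g^*(w,t)\le8g(w)$. By \eqref{eq:beur} this forces $\dist(w,K)\gtrsim t$. The reverse inequality is clear, so $r\asymp\dist(w,K)/R$.

Now fix the dyadic sizes of $m$ and $R$, and let $y=m\delta R^3\lesssim1$. The band $\{g\asymp y\}$ is covered by $O(1/y)$ images under $\Psi$ of squares of side comparable to $y$. Each of them has diameter at most a constant times its distance to $K$. By \eqref{eq:pack}, the point $w$ falls in a given one with probability $O(R^2\delta)$. The given sizes thus occur with probability $O(R^2\delta/y)=O(1/(mR))$. Summation gives the first estimate.

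For the second, fix $w\in K$. Consider the angles for which $m\le s$ and $R=|w-z|/r\gtrsim1$ has a given dyadic size. For them $t=|w-z|$ satisfies $\delta\le g^*(w,t)\lesssim s\delta R^3$. By \eqref{eq:beur}, this confines $t$ to $O(\log(2+sR))$ dyadic intervals, and by \eqref{eq:pack} each of these occurs with probability $O(R^2\delta)$. Summing over $R$ and integrating in $w$, we get $\E[N;\,m\le s]\lesssim\log(2s)$. Hence $\PP(N>s)\lesssim s^{-1}\log(2s)$.
\end{proof}

Combining \eqref{eq:beur} with the gradient estimate for harmonic functions gives
\begin{equation}\label{eq:holder}
|v(\zeta)-v(\zeta')|\lesssim m\langle\zeta\rangle^3|\zeta-\zeta'|^{1/2},\qquad|\zeta-\zeta'|\le1 .
\end{equation}
So the laws $\sQ_\delta$ are tight for locally uniform convergence. The bound on $N$ shows that blow-ups of measures of bounded mass are tight for vague convergence. We will often use Skorokhod's theorem in the following form. Given countably many tight sequences of functions of $\theta$, we may pass to a subsequence and realize uniform angles $\theta_j$ on one probability space so that all of them converge almost surely.

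\subsection{Profiles}
A \emph{profile} is a limit $(h,v)$ of blow-ups $(h_j,v_j)$ with $\delta_j\to0$. For $E\subset\R$ we let $\lambda_E$ be the image of Lebesgue measure on $E$ under the boundary values of $h$, and $\lambda=\lambda_\R$.

\begin{lem}\label{lem:profile}
In this situation $h_j\to h$ in measure on bounded real intervals, and $\lambda\le\Delta v$. If $\lambda=\Delta v$, then $v=v_h$.
\end{lem}

\begin{proof}
The image of a period strip under $h_j$ has bounded spherical area. By the Cauchy--Schwarz inequality, the spherical distance from $h_j(x)$ to $h_j(x+iy)$ is therefore $O(\sqrt y)$ in $L^2(dx)$ over a period, and likewise for $h$. This gives convergence in measure. Since $\Delta v_j\to\Delta v$ vaguely, $\lambda\le\Delta v$.

The function $v$ vanishes on $\partial h(\HH)$. Otherwise the $v_j$ would be positive on a disk around a boundary point, and branches of $h_j^{-1}$ would converge there to an inverse of $h$. Hence $v_h$ and $v-v_h$ are both subharmonic. The measure $\Delta(v_h-y)_+$ dominates the image of $dx$ under $h(\cdot+iy)$, so $\Delta v_h\ge\lambda$. If $\lambda=\Delta v$, then $v-v_h$ is harmonic on $\C$, and it vanishes on an open set.
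\end{proof}

For $x+iy\in\HH$, the \emph{zoom} $\Zo_{x+iy}(h,v)$ is defined by \eqref{eq:blow} with $(h,v,x,y)$ in place of $(\Psi,g,\theta,\delta)$. It is a continuous operation, it also acts on maps $h$ alone, and it sends the blow-up at $(\theta,\delta)$ to the one at $(\theta+\delta x,\delta y)$. In particular, $\sQ_\delta$ is invariant under $\Zo_{x+i}$.

\subsection{A transport lemma}
The next lemma says that local densities do not count any mass twice. We write $\nu'$ for the density, with respect to $\Delta v$, of the absolutely continuous part of a measure $\nu$.

\begin{lem}\label{lem:transport}
Let $\nu_j$ be positive measures on $K$ of mass $2\pi c_j$, and let $\delta_j\to0$. Suppose that almost surely the blow-ups at $(\theta_j,\delta_j)$ converge to $(h,v)$ and those of $\nu_j$ converge to $\nu$. Then, for every continuous probability density $\Pi$ on $\R$,
\[
\E\int_\R\Pi(x)\,\nu'(h(x))\,dx\le\liminf_j c_j .
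\]
\end{lem}

\begin{proof}
By monotone convergence we may instead take $\Pi\ge0$ of compact support with $\int\Pi\le1$. Fix $\eta>0$. For $w\in\C$, choose $d(w)$ so that the function $\chi_w(t)=(1-|w-\Psi(t)|/d(w))_+$ has integral $\eta\delta_j$ over a period, and set
\[
k_\theta(w)=\frac1\eta\int_\R\Pi(x)\,\chi_w(\theta+\delta_jx)\,dx .
\]
Then $\int_0^{2\pi}k_\theta(w)\,d\theta\le\delta_j$, so $\E\,\delta_j^{-1}\int k_\theta\,d\nu_j\le c_j$. Let $\lambda^\Pi=h_*(\Pi\,dx)$. By Lemma~\ref{lem:profile}, $k_{\theta_j}\circ\ell$ converges locally uniformly to
\[
k^\eta(\zeta)=\int\Big(1-\frac{|\zeta-w|}d\Big)_+d\lambda^\Pi(w)\ \Big/\int\Big(1-\frac{|\zeta-w|}d\Big)_+d\Delta v(w),
\]
where $d$ is the unique radius for which the denominator is $\eta$. Fatou's lemma gives $\E\int k^\eta\nu'\,d\Delta v\le\liminf c_j$. As $\eta\to0$, Besicovitch's differentiation theorem shows that $k^\eta\to d\lambda^\Pi/d\Delta v$ almost everywhere for $\Delta v$. We apply Fatou's lemma once more.
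\end{proof}

\section{Flat and twisting profiles}\label{s:profiles}

We call a univalent map $h$ on $\HH$ \emph{twisting} if $h'$ has a finite angular limit only on a null set. A profile is \emph{twisting} if $h$ is twisting and $\Delta v=\lambda$, so that $v=v_h$. It is \emph{flat} if, for some $b\ge0$,
\[
h=\id,\qquad v(\zeta)=v^b(\zeta):=\max\{\Im\zeta,\,-b\Im\zeta\}.
\]
In that case $\Delta v=(1+b)\,dx$.

\subsection{A jump formula}
We use three classical theorems.
\begin{enumerate}
\item[(F1)] If $h$ is twisting, then $\lambda$ is carried by a set of zero length (McMillan, Makarov, Pommerenke; see \cite[Ch.~VI]{GM}).
\item[(F2)] If $\omega_1,\omega_2$ are harmonic measures of disjoint simply connected domains, then $\omega_1(B(w,s))\,\omega_2(B(w,s))=O(s^2)$ as $s\to0$ (see \cite{BCGJ} and \cite[Ch.~VI]{GM}).
\item[(F3)] Let $X\subset\C$ be compact with connected complement. A measure on $\partial X$ which annihilates the polynomials vanishes on every set that is null for the harmonic measures of all components of the interior of $X$ (\cite{Bis}; see also \cite[Ch.~II]{Gam}).
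\end{enumerate}
On a smooth curve, Plemelj's formula involves boundary values from both sides. On a twisting boundary one side suffices.

\begin{lem}\label{lem:jump}
Let $(h,v)$ be a profile with $h$ twisting.

{\rm(i)} For every bounded interval $I$, the measures $\lambda_I$ and $\Delta v-\lambda_I$ are mutually singular.

{\rm(ii)} Let $\Phi\in L^1_{\rm loc}(\C)$ be holomorphic on $h(\HH)$, and suppose that $\beta=2\dbar\Phi$ is a locally finite measure. If $k=i(\Phi\circ h)h'$ has finite angular limits almost everywhere, then $\beta'(h(x))=k(x)$ for almost every $x$.
\end{lem}

\begin{proof}
Let $\Phi$ be as in (ii). By Egorov's theorem, almost all of $\R$ is covered by countably many compact sets $E$, of diameter less than one, such that $h$ and $k$ extend continuously to the closure of the rectifiable Jordan domain
\[
S=\{\xi:\dist(\Re\xi,E)<\Im\xi<1\}.
\]
We claim that for each such set
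\begin{equation}\label{eq:sing}
\beta-h_*(k\,dx|_E)\perp\lambda_E .
\end{equation}
Let $U=h(S)$. Stokes' formula on $S$ gives $2\dbar(\Phi1_U)=h_*(k\,d\xi|_{\partial S})$. Take a smooth cut-off $\chi$ equal to one near $\overline U$, and put $\beta_0=2\dbar(\chi\Phi1_{\C\setminus U})$. This is a finite measure on $X=\widehat\C\setminus U$, of total mass zero, whose Cauchy transform vanishes on $U$. So it annihilates all polynomials in $1/(\zeta-\zeta_0)$, where $\zeta_0\in U$ is fixed. Sweep the part of $\beta_0$ in the interior of $X$ to the boundary and apply (F3) in the variable $1/(\zeta-\zeta_0)$. We find that $\beta_0|_{\partial U}$ is absolutely continuous with respect to $\sum2^{-l}\omega_l$, where the $\omega_l$ are harmonic measures of the components of $\widehat\C\setminus\overline U$.

Since $\partial S$ is rectifiable, $\lambda_E$ is absolutely continuous with respect to the harmonic measure $\omega_U$. By (F1), $\limsup_{s\to0}\omega_U(B(w,s))/s=\infty$ for $\lambda_E$-almost every $w$. At these points (F2) gives $\liminf\omega_l(B(w,s))/\omega_U(B(w,s))=0$, so $\omega_l\perp\lambda_E$. Hence $\beta_0\perp\lambda_E$. This proves \eqref{eq:sing}, because $h(\partial S\setminus E)\subset h(\HH)$ is null for $\lambda$.

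For $\Phi=2\partial v$ we have $\beta=\Delta v$ and $k=1$. Thus $\Delta v-\lambda_E\perp\lambda_E$, which gives (i). For general $\Phi$ it now follows that, for almost every $x\in E$, the value $\beta'(h(x))$ lies in the convex hull of $k(E)$. We may choose the sets $E$ so that $k$ has arbitrarily small oscillation on each of them, and (ii) follows.
\end{proof}

\subsection{Invariant laws}

\begin{lem}\label{lem:dich}
A law on univalent maps which is invariant under all zooms is carried by the identity and the twisting maps. A law on profiles which is invariant under all zooms is carried by the flat and the twisting profiles.
\end{lem}

\begin{proof}
We treat profiles; for maps one simply omits $v$. Let $q$ be a Borel function with values in a separable metric space. Apply Poincar\'e recurrence to $\Zo_{i/2}$, and use invariance under $\Zo_{x+i}$ and Fubini's theorem. For almost every profile and almost every $x$, the value $q(\Zo_{x+i}(h,v))$ is then a limit point of $q(\Zo_{x+iy}(h,v))$ as $y\to0$.

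Suppose that $h$ is not twisting. By the theorems of Privalov and Egorov there is a compact $E$ of positive measure such that $h'$ is continuous and close to a non-zero constant near $E$ in the associated domain $\overline S$. Shrinking $E$, we have that $h$ is bi-Lipschitz and differentiable along $E$. At a density point $x$ of $E$, the zooms of $h$ tend to $\id$ and the correspondingly rescaled measures $\lambda_E$ tend to $dx$. By the Lebesgue--Besicovitch theorem, for almost every $x\in E$ there is a $c\ge1$ with $|\Delta v-c\lambda_E|(B(h(x),s))=o(s)$. So the Riesz measures of the zooms tend to $c\,dx$. Recurrence for $q=(h,\Delta v)$ yields $h=\id$ and $\Delta v=c\,dx$. Then $v-v^{c-1}$ is harmonic and vanishes on $\HH$, so the profile is flat.

Suppose that $h$ is twisting. Let $q$ be the ratio of the masses which $\Delta v-\lambda$ and $\Delta v$ give to $B(h(0),R)$, where $R\in\mathbb N$. By Lemma~\ref{lem:jump}(i), $q(\Zo_{x+iy}(h,v))\to0$ for almost every $x$. Recurrence, for all $R$, gives $\Delta v=\lambda$.
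\end{proof}

\subsection{Rough laws}
For a law $\sP$ on normalized univalent maps, let $\mathcal O(\sP)$ be the closure of $\{(\Zo_{iy})_*\sP:y\ge1\}$. This set is compact. We call $\sP$ \emph{rough} if every law in $\mathcal O(\sP)$ is carried by twisting maps. All laws in $\mathcal O(\sP)$ are then rough as well.

\begin{lem}\label{lem:one}
Let $\delta_j\to0$ and $\sQ_{\delta_j}\to\sQ$. If the law $\sP$ of $h$ under $\sQ$ is rough, then $\sQ$ is carried by twisting profiles. In particular, $\sQ$ is determined by $\sP$.
\end{lem}

\begin{proof}
Realize $(h_j,v_j)\to(h,v)$ almost surely. Let $M_j\to\infty$ so slowly that $M_j\delta_j\to0$, that all limit points of $\sP_{M_j\delta_j}$ lie in $\mathcal O(\sP)$, and that
\[
\beta_j:=\Delta v_j-(h_j)_*\big(dx|_{[-2M_j,2M_j]}\big)\longrightarrow\Delta v-\lambda
\]
in probability. The variables $h_j(0)$ are tight, by Lemma~\ref{lem:profile} and invariance under $\Zo_{x+i}$. It is therefore enough to show that for every $R$
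\begin{equation}\label{eq:other}
\beta_j\big(B(h_j(0),R)\big)\big/\Delta v_j\big(B(h_j(0),R)\big)\to0\quad\text{in probability}.
\end{equation}

Write the uniform angle as $\theta=\tilde\theta+M_j\delta_jx$, with $\tilde\theta$ uniform and $x$ independent and uniform in $[-1,1]$. We may assume that the blow-ups $(\tilde h_j,\tilde v_j)$ at $(\tilde\theta,M_j\delta_j)$ converge almost surely. The limit map is twisting. Put $\tilde\alpha_j=(\tilde h_j)_*(dx|_{[-1,1]})$ and $\tilde\beta_j=\Delta\tilde v_j-\tilde\alpha_j$. By Lemma~\ref{lem:jump}(i) their limits are mutually singular. Given $\eps>0$, there are thus open sets $U'\Subset U$ such that $\tilde\alpha_j(\C\setminus U')<\eps$ and $\tilde\beta_j(U)<\eps^2$ for large $j$. By Besicovitch's maximal inequality, for $x$ outside a set of measure $O(\eps)$, every disk $B$ with center $\tilde h_j(x)$ and radius less than $\dist(U',\partial U)$ satisfies $\tilde\beta_j(B)\le\eps\tilde\alpha_j(B)$.

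In these coordinates the disk in \eqref{eq:other} has center $\tilde h_j(x)$ and radius
\[
RM_j^{-1}|\tilde h_j'(x+i/M_j)|\lesssim R\,|\tilde h_j(x+i/M_j)-\tilde h_j(x)|,
\]
which tends to zero in measure by the proof of Lemma~\ref{lem:profile}. Every angle which contributes to $\beta_j$ also contributes to $\tilde\beta_j$. This proves \eqref{eq:other}.
\end{proof}

\section{The upper bound}\label{s:upper}

\subsection{The main estimate}
Put
\[
F_n(\xi)=\frac{T_n(\Psi(\xi))\,e^{in\xi}}{\|T_n\|_K},\qquad\sigma=\rho_{n,H}A_{n,H},\qquad X=\frac{|F_n(\theta+iH/n)|}{\sigma(\theta)} .
\]
Then $|F_n|\le1$ and $F_n(i\infty)=1/\W_n$. The polynomial $T_n/\|T_n\|_K$ competes in the definition of $A_{n,H}$, and $\log|F_n|$ is subharmonic. Hence
\begin{equation}\label{eq:triv}
|F_n(\theta+iH/n)|\le A_{n,H}(\theta),\qquad\E\log|F_n(\theta+iH/n)|\ge-\log\W_n .
\end{equation}
In blown-up coordinates,
\begin{equation}\label{eq:rho}
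\rho_{n,H}=\int_{-H}^He^{-|h(x)-i|^2}dx\ \Big/\int e^{-|\zeta-i|^2}d\Delta v(\zeta).
\end{equation}
For small $\delta$ the numerator is bounded below, by compactness and convergence in measure. Integration by parts bounds the denominator by $Cm$. So $1/\rho_{n,H}\lesssim m$, and Lemma~\ref{lem:tight} shows that $\log\rho_{n,H}$ and $\log^+X$ are uniformly integrable. The error that we wish to control is
\[
e(n,H)=\big|\log\W_n+\E\log\sigma\big|+\E|\log X| .
\]

\begin{prop}\label{prop:main}
Let $\mathcal K$ be a compact set of laws, each carried by flat and twisting profiles, on which the function $\sQ\mapsto\sQ(\mathrm{flat})$ is continuous. For every $\eps>0$ there is an $H_0$ with the following property. If $H\ge H_0$, and $n\to\infty$ along a sequence for which $\sQ_{H/n}$ converges to a law in $\mathcal K$, then $\limsup e(n,H)\le\eps$. If no law in $\mathcal K$ charges the flat profiles, then also $\limsup\E|\log\rho_{n,H}|\le\eps$.
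\end{prop}

The proof occupies this section and the next. We begin with two lemmas.

\subsection{The dual function}
By the Hahn--Banach theorem there is a complex measure $\mu$ on $K$, of total variation $2\pi$, which annihilates polynomials of degree less than $n$ and satisfies $\int w^n\,d\mu=2\pi\W_n$. Put
\[
f(z)=\frac1{2\pi}\int\frac{d\mu(w)}{z-w},\qquad G_n(\xi)=if(\Psi(\xi))\,\Psi'(\xi)\,e^{-in\xi}.
\]
Then $2\dbar f=\mu$ and $f(z)\sim\W_nz^{-n-1}$ at infinity. The function $G_n$ is periodic, and $G_n(i\infty)=\W_n$. From now on $N$ refers to $\nu=|\mu|$.

\begin{lem}\label{lem:dual}
For $y\ge1/n$ we have $\E|G_n(\theta+iy)|^{1/4}\lesssim1$. In particular, $\W_n\lesssim1$.
\end{lem}

\begin{proof}
By subharmonicity we may take $y=\delta=1/n$. We use a kernel of Dzyadyk's type \cite{DS}, as is done in \cite{And}. Let $\xi=\theta+i\delta$. For $w\in K$, the function $U_w(\xi)=1/(\Psi(\xi)-w)$ is univalent in the variable $e^{i\xi}$. By Koebe's growth theorem,
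\[
|U_w(\xi+t)-U_w(\xi)|\lesssim(1+n|t|)^4\,r/|z-w|^2,\qquad t\in\R .
\]
Let $J\ge0$ be a trigonometric polynomial of degree at most $n/2$ with $\int_{-\pi}^\pi J=1$ and $\int_{-\pi}^\pi J(t)(1+n|t|)^4dt\lesssim1$; the normalized cube of a Fej\'er kernel will do. The coefficient of $e^{ik\xi}$ in $U_w$ is a polynomial in $w$ of degree $k-1$. So
\[
q(w)=1-(z-w)\int_{-\pi}^\pi J(t)\,U_w(\xi+t)\,dt
\]
is a polynomial of degree at most $n/2$, with $q(z)=1$ and $|q(w)|\lesssim r/|z-w|$ on $K$. Since $\mu$ annihilates $(1-q(w)^2)/(z-w)$,
\[
|G_n(\xi)|=e\,nr\,|f(z)|\lesssim nr\int\frac{|q(w)|^2}{|z-w|}\,d|\mu|(w)\lesssim N .
\]
Now apply Lemma~\ref{lem:tight}.
\end{proof}

\subsection{From local functions to polynomials}

\begin{lem}\label{lem:ext}
Let $(h,v)$ be a blow-up at height $\delta=H/n$, with $H\ge2$. Let $p$ be holomorphic with $|p|\le e^{Hv}$ in $B(i,H^3)$. There are a cut-off $0\le\chi\le1$, supported in this disk and equal to one on $B(i,H^3/2)$, and a polynomial $P$ of degree at most $n+1$, such that
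\[
|P-\chi p|\lesssim m^2H^{-1}\langle\zeta\rangle^9e^{Hv}\quad\text{on }\C .
\]
\end{lem}

\begin{proof}
Take $\chi$ with $|\nabla\chi|\lesssim H^{-3}$. H\"ormander's theorem \cite[Theorem~4.4.2]{Hor}, with the subharmonic weight $2Hv+\log(1+|\zeta-i|^2)$, gives a solution of $\dbar u=p\,\dbar\chi$ with
\[
\int|u|^2e^{-2Hv}\langle\zeta\rangle^{-6}\,dA\lesssim\int|\dbar\chi|^2\langle\zeta\rangle^{-2}\,dA\lesssim H^{-6}.
\]
The function $P=\chi p-u$ is entire. As $Hv=n\log|\zeta|+O(1)$ at infinity, it is a polynomial of degree at most $n+1$. By \eqref{eq:holder}, $Hv$ varies by $O(1)$ on the disk around $\zeta$ of radius $s=(Hm\langle\zeta\rangle^3)^{-2}$. If $\chi$ is constant on this disk, the mean value inequality for $u$ gives $|u(\zeta)|e^{-Hv(\zeta)}\lesssim s^{-1}\langle\zeta\rangle^3H^{-3}$, as required. Otherwise we apply it to $P$. This adds a term $O(1)$, which is harmless because then $\langle\zeta\rangle\gtrsim H^3$.
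\end{proof}

\subsection{Passing to the limit}\label{ss:setup}
Let $S=S_{n,H}$ be the set of angles for which, with some $b\ge0$, the blow-up at height $H/n$ satisfies
\begin{equation}\label{eq:S}
|v-v^b|\le H^{-2}\ \text{ on }B(i,H^3),\qquad\big|\rho_{n,H}-(1+b)^{-1}\big|\le H^{-1}.
\end{equation}
If $H$ is fixed and $\sQ_{H/n}\to\sQ$, then $\liminf\PP(S)\ge\sQ(\mathrm{flat})$. This follows from \eqref{eq:rho}, Lemma~\ref{lem:profile} and Skorokhod's theorem.

Suppose that Proposition~\ref{prop:main} fails. By the hypotheses on $\mathcal K$ and a diagonal choice, there are $H_j\to\infty$ and $n_j$ such that, with $\delta_j=H_j/n_j$,
\[
H_j\delta_j\to0,\qquad\sQ_{\delta_j}\to\sQ\in\mathcal K,\qquad\liminf\PP(S_j)\ge\sQ(\mathrm{flat}),
\]
while the quantity in question exceeds $\eps$. We will show that it tends to zero along a subsequence. An index $j$ now means evaluation at $(n_j,H_j,\theta_j)$.

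Let $\mu_j$ be the blow-up of $\mu$, and let $\widetilde G_j(\xi)=G_{n_j}(\theta_j+\delta_j\xi)$. By Lemma~\ref{lem:dual}, $|\widetilde G_j|^{1/4}$ has a harmonic majorant on $\{\Im\xi>1/H_j\}$ whose value at $i$ has bounded expectation. We may therefore assume that almost surely these values, $m_j$ and $N_j$ converge, and that
\[
(h_j,v_j)\to(h,v),\quad|\mu_j|\to\nu,\quad\widetilde G_j\to G,\quad\sigma_j\to\sigma_\infty,\quad X_j\to X_\infty .
\]
Here $|G|^{1/4}$ has a harmonic majorant on $\HH$.

If $\theta_j\in S_j$ infinitely often, the limit is flat. Together with $\liminf\PP(S_j)\ge\sQ(\mathrm{flat})$ this shows, after passing to a subsequence, that almost surely one of the following cases occurs.

\smallskip
\emph{Twisting case.} The profile is twisting. Then $\rho_j\to1$ by \eqref{eq:rho}. We let $p_j$ be an extremal function for $A_j$, written in the variable $\zeta$.

\emph{Flat case.} We have $v=v^b$, and \eqref{eq:S} holds for large $j$ with $b_j\to b$. Then $\rho_j\to1/(1+b)$. The function $p_j=e^{-1/H_j}e^{-iH_j\zeta}$ competes for $A_j$, so $A_j\to1$.

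\smallskip
By uniform integrability, this already settles the assertion about $\log\rho_{n,H}$.

\subsection{The mass of the dual measure}

\begin{lem}\label{lem:upper}
We have $\limsup_j\big(\log\W_{n_j}+\E\log\sigma_j\big)\le0$.
\end{lem}

\begin{proof}
Let $\Pi(x)=1/(\pi(1+x^2))$. We claim that almost surely
\begin{equation}\label{eq:key}
\sigma_\infty|G(i)|\le\int\Pi(x)\,\nu'(h(x))\,dx .
\end{equation}
This concerns only the limit objects, so we may fix a sample and pass to further subsequences. Let $P_j$ be the polynomial obtained from $p_j$ by Lemma~\ref{lem:ext}, and put
\[
\Phi_j(\zeta)=\frac{P_j(\zeta)}{2\pi}\int\frac{d\mu_j(w)}{\zeta-w},\qquad
L_j(\xi)=P_j(h_j(\xi))\,e^{in_j(\theta_j+\delta_j\xi)} .
\]
Then
\begin{equation}\label{eq:prod}
2\dbar\Phi_j=P_j\mu_j,\qquad i(\Phi_j\circ h_j)\,h_j'=L_j\widetilde G_j .
\end{equation}
We may assume that $L_j\to L$ on $\HH$, where $|L|\le1$ and $|L(i)|=\lim A_j$.

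We check that $(\Phi_j)$ is precompact in $L^1_{\rm loc}(\C)$. Since $\Phi_j$ is bounded at infinity, it differs by a constant from the Cauchy transform of $P_j\mu_j$. Subtracting its Taylor polynomial of degree $11$ at $i$ leaves
\[
\frac{(\zeta-i)^{12}}{2\pi}\int\frac{P_j(w)}{(w-i)^{12}}\,\frac{d\mu_j(w)}{\zeta-w}.
\]
On the support of $\mu_j$ we have $v_j=0$ and $|w-i|\gtrsim1$. So the measures $(w-i)^{-12}P_j\mu_j$ have total variation $O(N_j)$ for large $j$, and their Cauchy transforms are precompact in $L^1_{\rm loc}$. The Taylor coefficients are bounded by \eqref{eq:prod}.

Thus we may assume $\Phi_j\to\Phi$. The limit is holomorphic on $h(\HH)$, and $i(\Phi\circ h)h'=LG$. Since $|P_j|\le1+o(1)$ locally uniformly on the support of $\mu_j$, the measure $\beta=2\dbar\Phi$ satisfies $|\beta|\le\nu$.

In the twisting case, Lemma~\ref{lem:jump}(ii) gives $|LG|(x)\le\nu'(h(x))$ almost everywhere.

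In the flat case, repeat the construction with $\tilde p_j=e^{-1/H_j}e^{iH_jb_j\zeta}$ to get $\widetilde P_j$ and $\widetilde\Phi_j$. Locally uniformly in the lower half-plane, $|\widetilde P_j|e^{-H_jv_j}\to1$ and $|P_j|e^{-H_jv_j}\to0$. Since $\Phi_j=(P_j/\widetilde P_j)\widetilde\Phi_j$ and $\widetilde\Phi_j$ is bounded in $L^1_{\rm loc}$, we have $\Phi=0$ there. The classical jump formula on the line gives $LG=d\beta/dx$, whence $|LG|\le(1+b)\nu'$ almost everywhere.

In both cases $(\lim\rho_j)|LG|\le\nu'\circ h$ on $\R$. As $|LG|^{1/4}$ has a harmonic majorant, $|LG|(i)\le\exp\int\Pi\log|LG|\le\int\Pi\,|LG|$. This proves \eqref{eq:key}.

Lemma~\ref{lem:transport} now gives $\E[\sigma_\infty|G(i)|]\le1$. By subharmonicity, $\log\W_{n_j}\le\E\log|\widetilde G_j(i)|$. The variables $\log^+|\widetilde G_j(i)|$ are uniformly integrable by Lemma~\ref{lem:dual}. Fatou's lemma and Jensen's inequality yield
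\[
\limsup_j\big(\log\W_{n_j}+\E\log\sigma_j\big)\le\E\log\big(\sigma_\infty|G(i)|\big)\le0.\qedhere
\]
\end{proof}

\section{The lower bound}\label{s:lower}

We remain in the setting of Section~\ref{ss:setup}.

\subsection{The two sides of a flat profile}
Fix a sample in the flat case and let $\widehat T_j=T_{n_j}\circ\ell/\|T_{n_j}\|_K$. By \eqref{eq:S}, along a subsequence,
\[
\widehat T_j\,e^{iH_j\zeta}\to F_+\ \text{ in }\HH,\qquad\widehat T_j\,e^{-iH_jb_j\zeta}\to F_-\ \text{ in }-\HH,
\]
where $|F_\pm|\le1$. The following is a limiting form of Visser's inequality \cite{Vis} for the extreme coefficients of a trigonometric polynomial.

\begin{lem}\label{lem:visser}
Almost everywhere on $\R$ we have $|F_+|+|F_-|\le1$.
\end{lem}

\begin{proof}
Let $|c|=1$ and $s_j=H_j(1+b_j)$, and consider
\[
\widehat T_j(\zeta)\,e^{iH_j\zeta}\big/\big(1-c\,e^{is_j\zeta}\big).
\]
On a fixed disk, the poles are real and $2\pi/s_j$ apart, with residues of modulus at most $(1+o(1))/s_j$. At distance $d$ from the nearest pole the function is $O(1+1/(s_jd))$. It therefore converges in $L^1_{\rm loc}$, to $F_+$ above the real line and to $-\bar cF_-$ below it. By the bound on the residues, $2\dbar$ of the limit is dominated by $dx$. So the jump satisfies $|F_++\bar cF_-|\le1$. Let $c$ run through a countable dense set.
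\end{proof}

\subsection{Asymptotics of Widom factors}

\begin{lem}\label{lem:lower}
We have $\E X_\infty\le1$.
\end{lem}

\begin{proof}
In the twisting case $X_\infty\le1$ by \eqref{eq:triv}. It remains to prove that $\E[X_\infty;\mathrm{flat}]\le\sQ(\mathrm{flat})$. For $M\in\mathbb N$, set
\[
Y_j(\theta)=\min\big\{M,\ |F_{n_j}(\theta+i\delta_j)|/\rho_{n_j,H_j}(\theta)\big\}\,1_{S_j}(\theta).
\]
Then $Y_j(\theta_j)$ tends to $\min\{M,X_\infty\}$ in the flat case and to $0$ otherwise. We may assume that the blow-ups of $\Psi_*(Y_j\,d\theta)$ converge almost surely, say to $\upsilon\le M\Delta v$. Let $\Pi_y(x)=y/(\pi(x^2+y^2))$. Lemma~\ref{lem:transport}, applied to $\Psi_*((M-Y_j)\,d\theta)$, gives
\begin{equation}\label{eq:Y}
\E\big[\min\{M,X_\infty\};\mathrm{flat}\big]\le\E\int\Pi_y(x)\,\upsilon'(h(x))\,dx .
\end{equation}

In the twisting case no zoom of the limit is flat, so for every $x$ the angle $\theta_j+\delta_jx$ is eventually outside $S_j$. These angles account for all of $\Delta v=\lambda$. Hence $\upsilon=0$.

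Consider the flat case. The angles $\theta_j+\delta_jx$ account for the part $dx$ of $\Delta v=(1+b)\,dx$. By \eqref{eq:rho}, the lower limit of $\rho_{n_j,H_j}$ at these angles is at least $1/(1+b)$. So they contribute at most $(1+b)|F_+(x+i)|\,dx$ to $\upsilon$.

If $b>0$, there are angles $\theta_j^*$ with $\ell^{-1}(\Psi(\theta_j^*+i\delta_j))\to-i/b$. The maps $\ell^{-1}(\Psi(\theta_j^*+\delta_j\xi))$ form a normal family. Any limit $h^*$ satisfies $v^b(h^*(\xi))=\Im\xi$, so $h^*(\xi)=-\xi/b$. The angles $\theta_j^*+\delta_jx$ thus account for the remaining part $b\,dx$ of $\Delta v$, and at these angles the lower limit of $\rho_{n_j,H_j}$ is at least $b/(1+b)$. Altogether,
\[
\upsilon'(x)\le|F_+(x+i)|+|F_-(x-i/b)|,
\]
where the last term is absent if $b=0$. By subharmonicity, $\int\Pi_y\upsilon'$ is at most $\int\Pi_{y+1}|F_+|+\int\Pi_{y+1/b}|F_-|$. By Lemma~\ref{lem:visser} this is at most $1+o(1)$ as $y\to\infty$. Since $\upsilon'\le M$, we may let $y\to\infty$ in \eqref{eq:Y}. Then we let $M\to\infty$.
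\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We have
\[
\E\log X_j=\big(\E\log|F_{n_j}(\theta+i\delta_j)|+\log\W_{n_j}\big)-\big(\log\W_{n_j}+\E\log\sigma_j\big).
\]
The first bracket is non-negative by \eqref{eq:triv}, and the second is at most $o(1)$ by Lemma~\ref{lem:upper}. On the other hand, uniform integrability of $\log^+X_j$ and Lemma~\ref{lem:lower} give
\[
\limsup\E\log X_j\le\E\log X_\infty\le\log\E X_\infty\le0 .
\]
So both brackets tend to zero, and equality in Jensen's inequality forces $X_\infty=1$. Hence $\E\log^+X_j\to0$, and then $\E|\log X_j|\to0$. Thus $e(n_j,H_j)\to0$, which is the desired contradiction.
\end{proof}

\section{Szeg\H o--Widom asymptotics}\label{s:SW}

\subsection{Arbitrary continua}
Suppose that $e(n,H_n)\to0$ and $\delta=H_n/n\to0$ along a sequence. Then both conclusions of Theorem~\ref{thm:A} hold along it. The first is immediate, as $\log D_n(\infty)=\E\log\sigma$. For the second, factor $F_n(\xi+i\delta)$, as a function of $e^{i\xi}$, into inner and outer parts which are positive at the origin. The inner part is at least $\exp(-e(n,H_n))$ there, so it tends to $1$ locally uniformly. The logarithm of the boundary modulus differs from $\log\sigma$ by $o(1)$ in $L^1$, so the outer part is $(1+o(1))D_n\circ\Psi$. The shift by $i\delta$ does not matter, because $\E|\log\sigma|$ is bounded by Lemma~\ref{lem:dual}.

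\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\overline H_n\to\infty$ be the prescribed bound, which we may take increasing and at most $\log n$. Put $b_k=2^{2^k}$, and choose $n$ at random in $[b_k,b_{k+1})$ with probability proportional to $1/n$. We claim the following. Given $\eps$ and $H_1$, for all large $k$ there is an $H\in[H_1,\overline H_{b_k}]$ such that $e(n,H)\le2\eps$ with probability at least $1-2\eps$.

It is enough to prove this along a subsequence on which the distribution of the random law $\sQ_{1/n}$ converges, say to $\mathfrak m$. By tightness and continuity of the zoom, $\sQ_\delta$ and $\sQ_{\delta'}$ are asymptotically equal when $\delta\to0$ and $\delta'/\delta\to1$. Since $\log n$ is essentially uniform on a long interval, the distribution of $\sQ_{H/n}$ tends to $\mathfrak m$ for every fixed $H>0$. The barycenter of $\mathfrak m$ is therefore invariant under all zooms. By Lemma~\ref{lem:dich}, $\mathfrak m$-almost every law is carried by flat and twisting profiles. Lusin's theorem provides a set $\mathcal K$ as in Proposition~\ref{prop:main} with $\mathfrak m(\mathcal K)>1-\eps$. Fix $H\ge\max\{H_0,H_1\}$, and realize the random degrees so that $\sQ_{H/n}$ converges almost surely. The proposition gives $\limsup e(n,H)\le\eps$ with probability greater than $1-\eps$, and the claim follows.

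Now let $\eps\to0$ and $H_1\to\infty$ slowly with $k$, and let $H_n$ be the resulting value of $H$ on the $k$th block. The exceptional degrees in this block have $\sum1/n=o(2^k)$, so they form a set of logarithmic density zero. Off this set $e(n,H_n)\to0$.
\end{proof}

\subsection{Convergence of the Widom factors}
The \emph{mirror image} of a map $h$ is $-\overline{h(-\bar\xi)}$. A function of $h$ is \emph{symmetric} if it is invariant under this operation. For instance, $a_H$ is symmetric.

\begin{prop}\label{prop:rough}
Suppose that $\sP_{1/n}\to\sP$ along a sequence of degrees, with $\sP$ rough. Then the limit defining $\W(\sP)$ in \eqref{eq:WP} exists and is finite, and $\W_n\to\W(\sP)$ along the sequence.

If in addition $u(h_{\theta,1/n})\to\int u\,d\sP$ weakly in $L^2(d\theta)$ for every bounded continuous symmetric $u$, then $T_n/\phi^n\to1$ locally uniformly on $\Omega$ along the sequence.
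\end{prop}

\begin{proof}
Let $\mathcal K$ consist of the limit points of $\sQ_\delta$ as $\delta\to0$ under which the law of $h$ lies in $\mathcal O(\sP)$. This set is compact, and by Lemma~\ref{lem:one} its members are carried by twisting profiles. The same lemma shows that $\sQ_{H/n}$ converges to a member of $\mathcal K$ for each $H\ge1$. By Proposition~\ref{prop:main},
\begin{equation}\label{eq:Aonly}
\lim_{H\to\infty}\limsup_n\big|\log\W_n+\E\log A_{n,H}\big|=0 .
\end{equation}
Define $a_{H,R}(h,v)$ in the same way as $a_H$, but with $p$ holomorphic and bounded by $e^v$ only in the disk with center $h(iH)$ and radius $RH|h'(iH)|$. Its logarithm is a continuous function of $(h,v)$ with values in $[-H,0]$. On the blow-up at $(\theta,1/n)$, it equals $\log A_{n,H}(\theta)$ if $R=H^3$. On twisting profiles $a_{H,R}\downarrow a_H$ as $R\to\infty$, by normal families. The inequalities \eqref{eq:triv} hold for every $R$, and therefore
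\begin{equation}\label{eq:sand}
\limsup_n(-\log\W_n)\le\int\log a_H\,d\sP\le\lim_n\E\log A_{n,H}.
\end{equation}
With \eqref{eq:Aonly} and Lemma~\ref{lem:dual}, this proves the first assertion.

On twisting profiles $\log a_{H,H^3}$ is a bounded symmetric Borel function of $h$. Approximating it in $L^1(\sP)$ by continuous symmetric functions, we see that under the extra hypothesis $\log A_{n,H}$ tends weakly to a constant for each fixed $H$. Let $H_n\to\infty$ slowly. Then $e(n,H_n)\to0$, and each Fourier coefficient of $\log\sigma$ other than the mean tends to zero. So $D_n/D_n(\infty)\to1$, and the second assertion follows.
\end{proof}

\begin{lem}\label{lem:strict}
Let $\sP$ be as in Proposition~\ref{prop:rough}, and suppose that it is invariant under every $\Zo_{iy}$. Then $\W(\sP)>1$.
\end{lem}

\begin{proof}
If $\W(\sP)=1$, then $a_1=1$ almost surely by \eqref{eq:sand}. By the maximum principle there is an entire $p$ with $|p|\le e^{v_h}$ and $p(h(\xi))=e^{-i\xi}$. Applying this to $\Zo_{ik}h$ gives entire functions $p_k$ with $p_k(h(\xi))=e^{-i\xi/k}$. Thus $p=p_k^k$ for all $k$, and $p$ has no zeros. Write $p=e^{-iq}$ with $q\circ h=\id$. Off $h(\HH)$ we have $\Im q\le0$, so the entire function $q$ takes each value in $\HH$ exactly once. By Picard's theorem $q$ is affine. Then $h=\id$, which is not twisting.
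\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The limit $\sP$ is invariant under all zooms. By Lemma~\ref{lem:dich} it is carried by twisting maps. It is rough, because $\mathcal O(\sP)=\{\sP\}$. Proposition~\ref{prop:rough} and Lemma~\ref{lem:strict} apply.
\end{proof}

\section{Two fractal arcs}\label{s:ex}

\subsection{The Koch snowflake and the Koch arc}
The ergodic study of harmonic measure on self-similar sets goes back to Carleson \cite{Car}. What we need is a renewal theorem in the spirit of \cite{Lal}, and we give a direct argument.

Let $\Gamma$ be the Koch arc from $0$ to $1$, with its bumps on the upper side. Let $K$ be the snowflake having $\Gamma$ as one of its three sides. For each $k$, the curve $\partial K$ consists of $3\cdot4^k$ copies $S(\Gamma)$, where $S$ is complex affine and the upper side of the copy faces $\Omega$.

Fix $x_0$ such that $\Psi(x_0)$ is an interior point of $\Gamma$. Let $B$ be a small disk centered at $x_0$, and let $I$ be the middle half of $B\cap\R$. Denote by $\mathcal A$ the set of univalent functions $a$ on $B$, real and increasing on $B\cap\R$, such that
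\begin{equation}\label{eq:conj}
\Psi\circ a=S\circ\Psi\ \text{ on }B\cap\HH\qquad\text{for some complex affine }S.
\end{equation}
The curve $\partial K$ has bounded turning. If $B$ is small enough, $S(\Psi(B\cap\HH))$ therefore lies in $\Omega$ for every copy $S(\Gamma)$, and by Schwarz reflection every copy gives an element of $\mathcal A$. Each subarc of $\partial K$ contains a copy of comparable diameter, and $\phi^{-1}$ is quasisymmetric on the circle \cite[Ch.~5]{Pom}. Hence there is a $c>0$ such that
\begin{equation}\label{eq:SS}
\text{each interval $J$ with $|J|\le1$ contains some }a(I),\ a\in\mathcal A,\ \text{with }|a(I)|\ge c|J| .
\end{equation}

\begin{prop}\label{prop:koch}
There is a law $\sP$ with no atom at $\id$ such that, for both the snowflake and the arc, $u(h_{\theta,\delta})\to\int u\,d\sP$ weakly in $L^2(d\theta)$ as $\delta\to0$, for every bounded continuous $u$.
\end{prop}

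\begin{proof}
We start with the snowflake. The function $U(x,t)=u(h_{x,e^{-t}})$ is uniformly continuous in $t\ge0$, uniformly in $x$. By \eqref{eq:conj} and Koebe's distortion theorem for $a$,
\begin{equation}\label{eq:renew}
U\big(a(x),t-\log a'(x)\big)=U(x,t)+o(1),\qquad t\to\infty,
\end{equation}
uniformly in $x\in I$ and $a\in\mathcal A$. Let $\mathcal L$ be the set of functions $V$ for which there are $t_j\to\infty$ with $U(\cdot,t+t_j)\to V(\cdot,t)$ weakly for every $t$. This set is closed under shifts in $t$ and under limits of the same kind. Its members may be taken equicontinuous in $t$, and they satisfy \eqref{eq:renew} with no error term for almost every $x\in I$.

\emph{Some member of $\mathcal L$ is constant on $I\times\R$.} Take $V\in\mathcal L$ and a point $x_1$ which is a Lebesgue point of $V(\cdot,t)$ for all $t$. Put $f=V(x_1,\cdot)$. By \eqref{eq:SS} there are $a_k\in\mathcal A$ with $a_k(I)\subset[x_1,x_1+1/k]$ and $|a_k(I)|\ge c/k$. Along a subsequence, $(a_k-a_k(x_0))/a_k'(x_0)$ tends to a univalent map $b$, and
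\[
V\big(x,t+\log a_k'(x_0)\big)=V\Big(a_k(x),\,t-\log\frac{a_k'(x)}{a_k'(x_0)}\Big)\to f\big(t-\log b'(x)\big)
\]
in measure on $I$. So some member of $\mathcal L$ equals $f(t-\log b'(x))$ on $I\times\R$. If $a\in\mathcal A$ maps $I$ into itself, the exact form of \eqref{eq:renew} says that $\log((b\circ a)'(x)/b'(x))$ is a period of $f$ for each $x\in I$.

Suppose that $f$ is not constant. Its periods are then discrete, so $b\circ a=\alpha\circ b$ for a real affine map $\alpha$. Choose two elements of $\mathcal A$ which map $I$ onto very short disjoint intervals near $x_0$. They map the disk $B'$ with diameter $I$ into itself, and they give contractions $\alpha_1,\alpha_2$ with distinct fixed points. The function $\widetilde\Psi=\Psi\circ b^{-1}$ on $b(B'\cap\HH)$ satisfies $\widetilde\Psi\circ\alpha_l=S_l\circ\widetilde\Psi$ for $l=1,2$. The first relation extends $\widetilde\Psi$ holomorphically to $\HH$, and both relations persist there. The commutator of $\alpha_1$ and $\alpha_2$ is a non-trivial translation, and that of $S_1$ and $S_2$ is a translation. So $\widetilde\Psi'$ is periodic. Conjugating by powers of $\alpha_1$ produces arbitrarily small periods, so $\widetilde\Psi$ is affine. Then $\Psi(I)$ is a line segment, which is false. Hence $f$ is a constant $c_u$.

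\emph{Convergence.} Fix an interval $J$ and $\eps>0$. Cut $J$ into pieces of a small length $s$. Remove from each piece an interval given by \eqref{eq:SS}, repeat this a bounded number of times in what is left, and discard the removed intervals which are very short. We obtain an $M=M(\eps)$ such that, for every small $s$, all but a fraction $\eps$ of $J$ is covered by disjoint intervals $a(I)$ with lengths in $[s/M,s]$.

Take $s=e^{t_0-t}$. By \eqref{eq:renew}, the mean of $U(\cdot,t)$ over such an interval is
\[
\int_IU\big(x,t_0+\log(a'(x)/s)\big)\,\frac{a'(x)}{|a(I)|}\,dx
\]
up to an error which tends to zero as $t_0\to\infty$. The functions $\log(a'/s)$ and $a'/|a(I)|$ range over a precompact subset of $C(I)$. By the previous step, we can choose $t_0$ so that all these means are within $\eps$ of $c_u$, for every large $t$. Thus $U(\cdot,t)\to c_u$ weakly, and $u\mapsto c_u$ defines $\sP$.

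\emph{No atom at the identity.} Let $h_{\theta_j,\delta_j}\to h$ with $\delta_j\to0$. Apply \eqref{eq:SS} to $[\theta_j,\theta_j+\delta_j]$ and pass to the limit in \eqref{eq:conj}. We get $h\circ a=S\circ\Psi$ with $a$ real and univalent and $S$ affine. If $h=\id$, then $\Psi(I)$ is again a segment.

\emph{The arc.} Let $\zeta_0=\frac12+\frac{\sqrt3}6i$ be the apex of $\Gamma$. The map $\zeta\mapsto\zeta_0(1-\zeta)$ sends $\Gamma$ onto its left half and the upper side to the lower side. The right half is symmetric. So each of the two sides of $\Gamma$ is, away from finitely many points, locally an affine copy of the outer side of the snowflake. Near all but finitely many angles, the exterior map of the arc thus satisfies $\Psi_\Gamma\circ a=S\circ\Psi$, with $a$ real and conformal and $S$ affine. As in \eqref{eq:renew}, this transfers the weak convergence from $K$ to $\Gamma$.
\end{proof}

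Theorem~\ref{thm:C}(a) now follows from Theorem~\ref{thm:B} and Proposition~\ref{prop:rough}.

\subsection{SLE arcs}
Let $K$ be as in Theorem~\ref{thm:C}(b); it is almost surely a Jordan arc \cite{RS,Law}. We write $\mathbf E$ for expectation over the curve. As in \cite{RS,BS}, we work with the reverse Loewner flow. For every $t\ge0$ we have $\Psi=\Psi_t\circ Y_t$, where $\Psi_t$ is the exterior map of the initial subarc of capacity $e^{-t}$ and
\[
\partial_tY_t(\xi)=-\cot\frac{Y_t(\xi)-V_t}2,\qquad Y_0(\xi)=\xi .
\]
Here $V$ is a Brownian motion of variance $\kappa t$ with uniform starting point. We write $[f]=i+(f-f(i))/f'(i)$ for the normalization of a map $f$.

We also need the chordal flow $\partial_tZ_t=-2/(Z_t-B_t)$, $Z_0=\id$, where $B$ is a Brownian motion of variance $\kappa t$ started at $0$. The set $\HH\setminus Z_1(\HH)$ is distributed, up to translation, as a chordal $\mathrm{SLE}_\kappa$ arc.

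\begin{lem}\label{lem:chordal}
Almost surely there is a univalent map $Z_\infty$ such that $[f\circ Z_T]\to Z_\infty$ as $T\to\infty$, uniformly over univalent $f$ on $\HH$. The law of $Z_\infty$ has no atoms.
\end{lem}

\begin{proof}
Write $Z_t(i)-B_t=x_t+iy_t$. In the clock $ds=dt/y_t^2$, which runs forever since $y_t^2\le1+4t$, the ratio $q=x/y$ is a diffusion with constant variance and drift $-4q/(1+q^2)$. It is therefore recurrent. Also $d\log(|Z_t'(i)|/y_t)=-4(1+q^2)^{-2}ds$, so $|Z_T'(i)|/y_T\to0$. Thus $Z_T$ maps each compact set to a set of vanishing hyperbolic diameter, on which every univalent $f$ is nearly affine. Hence $[f\circ Z_T]-[Z_T]\to0$ uniformly in $f$. Taking for $f$ the flow after time $T$ shows that $[Z_T]$ converges.

By Brownian scaling, the law of $Z_\infty$ is invariant under the connected group $\{\Zo_{iy}\}$. An atom must therefore be a fixed point of this group. A fixed point satisfies $Z_\infty''/Z_\infty'=c/\xi$, so it is analytic across $\R\setminus\{0\}$. But $Z_\infty=f\circ Z_1$ with $f$ univalent on $\HH$. The arc $\HH\setminus Z_1(\HH)$ would then have dimension one, whereas almost surely its dimension is $1+\kappa/8$ \cite{Bef}.
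\end{proof}

\begin{prop}\label{prop:sle}
There are deterministic laws $\sP_+$ and $\sP_-$, and random signs $\epsilon(\theta)$, such that for every interval $J$ and every bounded continuous $u$,
\begin{equation}\label{eq:sle}
\int_J\Big(u(h_{\theta,\delta})-\int u\,d\sP_{\epsilon(\theta)}\Big)d\theta\to0\quad\text{in probability as }\delta\to0 .
\end{equation}
The two laws are mirror images of each other, invariant under every $\Zo_{iy}$, and carried by twisting maps.
\end{prop}

\begin{proof}
Fix $\theta$, and take $x_t=Y_t(\theta)-V_t$ in $(0,2\pi)$. This diffusion is attracted by the endpoints and reaches one of them at a finite time $\tau(\theta)$. Let $\epsilon(\theta)=+1$ if it reaches $0$, and $\epsilon(\theta)=-1$ otherwise. By symmetry each sign has probability $\frac12$. The distance between two surviving points increases along the flow, so at most two angles share the same value of $\tau$.

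\emph{Before the collision.} Put $s_t=\sin(x_t/2)$ and $\eta_t=\delta Y_t'(\theta)/(2s_t)$. We have $\partial_t\log Y_t'(\theta)=1/(2s_t^2)$, so $\eta_t\to\infty$ as $t\uparrow\tau$. Fix a small $\eta>0$, and let $S$ be the first time at which $\eta_t\ge\eta$. As $\delta\to0$ we have $S\uparrow\tau$ and $d:=2s_S\to0$.

By It\^o's formula, $1/s_t$ has non-negative drift. So the drift of $\eta_t$ is at least $\eta_t/(2s_t^2)$, and $\mathbf E\int_0^S\eta_ts_t^{-2}dt\le2\eta$. Call the event $\int_0^S\eta_ts_t^{-2}dt\le\sqrt\eta$ \emph{good}. It has probability at least $1-2\sqrt\eta$. The difference $\Delta_t=Y_t(\theta+\delta\xi)-Y_t(\theta)$ satisfies
\[
\partial_t\log\big(\Delta_t/Y_t'(\theta)\big)=O\big(|\Delta_t|/s_t^3\big)\quad\text{as long as }|\Delta_t|\le s_t .
\]
While $|\Delta_t|\le2\delta|\xi|Y_t'(\theta)=4|\xi|\eta_ts_t$, the right-hand side is $O(|\xi|\eta_t/s_t^2)$. On the good event a continuity argument therefore gives, for $|\xi|\le\eta^{-1/4}$ and $\delta\to0$,
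\begin{equation}\label{eq:w}
w(\xi):=\frac{Y_S(\theta+\delta\xi)-V_S}d=\epsilon(\theta)+o(1)+\eta\xi\big(1+O(\eta^{1/4})\big).
\end{equation}
Here $V_S$ is taken modulo $2\pi$ as close as possible to $Y_S(\theta)$. With probability tending to one, $\epsilon(\theta)$ equals the sign $\epsilon'$ of $w(0)$, which is known at time $S$.

\emph{After the collision.} The process $B_t=(V_{S+d^2t}-V_S)/d$ is a Brownian motion independent of the past up to time $S$. Rescaled by $d$, the flow during $[S,S+d^2T]$ differs from the chordal flow $Z_T$ driven by $B$ by $o(1)$ on compact sets as $\delta\to0$. The remaining map $\Psi_{S+d^2T}$, rescaled and normalized, has only univalent limits. Lemma~\ref{lem:chordal} and \eqref{eq:w} give
\begin{equation}\label{eq:approx}
\lim_{\eta\to0}\limsup_{T\to\infty}\limsup_{\delta\to0}\ \mathbf E\,\Big|u(h_{\theta,\delta})-u\big([Z_T(\epsilon'+\eta\,\cdot)]\big)\Big|=0 .
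\end{equation}
Given $\epsilon'$, the law of the second term does not depend on $\delta$. Hence the conditional law of $h_{\theta,\delta}$ given $\epsilon(\theta)=\pm1$ converges, and we call the limit $\sP_\pm$. These laws are mirror images of each other and are invariant under $\Zo_{iy}$.

For almost every pair of angles we have $\tau(\theta_1)\ne\tau(\theta_2)$ almost surely. The two time intervals $[S,S+d^2T]$ are then disjoint for small $\delta$. Subtract from the second term in \eqref{eq:approx} its conditional mean given $\epsilon'$. The result has conditional mean zero at time $S$ and is known at time $S+d^2T$. So the expected product of these variables for $\theta_1$ and $\theta_2$ tends to zero. By \eqref{eq:approx} and dominated convergence, the second moment of the integral in \eqref{eq:sle} tends to zero.

\emph{Twisting.} The law $\sP=\frac12(\sP_++\sP_-)$ is the limit of $\mathbf E\,\sP_\delta$, so it is invariant under all zooms. Fix $\eta$, and pass to a joint subsequential limit in law as $\delta\to0$. On the good event the limit of $h_{\theta,\delta}$ is $[Z_\infty\circ w]$, where $w$ is non-constant, and $Z_\infty$ is independent of $w$ and of the good event. The equation $[Z_\infty\circ w]=\id$ determines $Z_\infty$ from $w$, so by Lemma~\ref{lem:chordal} it has probability zero. Thus $\sP(\{\id\})\le2\sqrt\eta$ for every small $\eta$. Lemma~\ref{lem:dich} completes the proof.
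\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(b)]
Every sequence of degrees has a subsequence along which \eqref{eq:sle}, with $\delta=1/n$, holds almost surely for all $J$ and $u$. Along it, $\sP_{1/n}$ tends to a random convex combination of $\sP_+$ and $\sP_-$. This law is invariant under $\Zo_{iy}$ and carried by twisting maps, so it is rough. A symmetric function has the same integral for $\sP_+$ and for $\sP_-$. Proposition~\ref{prop:rough} therefore gives $\W_n\to w_\kappa:=\W(\sP_+)$ and $T_n/\phi^n\to1$ almost surely along the subsequence. This is convergence in probability, and $w_\kappa>1$ by Lemma~\ref{lem:strict}.
\end{proof}

\end{document}
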